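\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{claim}[thm]{Claim}

\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
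\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\wdeg}{wdeg}

\title{Uniform bounds for bipartite Diophantine tuples and ratios of polynomial values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_1,\ldots,f_r$ be integer polynomials without repeated roots. We prove that the number of integer points on an irreducible curve $f_1(x_1)/a_1=\cdots=f_r(x_r)/a_r$ with at least three points at infinity is bounded independently of $a_1,\ldots,a_r$. This settles a question of Tsang and Yip on bipartite Diophantine tuples, unconditionally and for every exponent. It also shows that if $f$ has degree at least three and no repeated root, then every rational number other than $0,\pm1$ has $O_f(1)$ representations as a ratio of two values of $f$ at integers.
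\end{abstract}

\maketitle

\section{Introduction}

A \emph{Diophantine tuple} is a set of positive integers in which the product of any two distinct elements is one less than a square. The book of Dujella \cite{D24} describes these sets and their many relatives. He, Togb\'e, and Ziegler \cite{HTZ19} showed that such a set has at most four elements, and Dujella, Kazalicki, and Slijep\v{c}evi\'c \cite{DKS26} have recently proved that all quadruples are regular. A basic device in this subject is to sort the elements: the small ones define a curve, and the large ones give large integer points on it. This paper concerns the bipartite problem, where the elements defining the curve may be far larger than the points to be counted.

Let $k\geq2$ and $n\neq0$ be integers. Following Yip \cite{Y24}, a pair $(A,B)$ of sets of positive integers with $|A|,|B|\geq2$ is a \emph{bipartite Diophantine tuple with property $BD_k(n)$} if $ab+n$ is a $k$-th power whenever $a\in A$ and $b\in B$. Tsang and Yip asked how many elements on one side are needed to bound the other side.

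\begin{question}[{\cite[Question 1.3]{TY}}]\label{q}
Determine the least integer $\ell=\ell(k,n)\geq2$ such that $|B|$ is bounded in terms of $k$ and $n$ alone, over all pairs $(A,B)$ with property $BD_k(n)$ and $|A|=\ell$.
\end{question}

For $k\geq3$, bounds under the extra hypothesis that $A$ lies below $B$ are due to Bugeaud and Dujella \cite{BD03} when $n=1$, and to Tsang and Yip \cite{TY} in general. Without this hypothesis, Yip \cite{Y24} proved that $\ell\leq9,6,5,4$ for $k=3$, $k=4$, $k=5$, $k\geq6$, respectively. Under the ABC conjecture, Tsang and Yip \cite[Theorem 1.4]{TY} lowered these bounds to $5,3,3,2$. Croot and Yip \cite{CY25} deduced $\ell=2$ for $k\geq25$ from the Lander--Parkin--Selfridge conjecture. For $k=2$, the uniformity conjecture \cite{CHM} gives $\ell\leq5$, while unconditionally even the boundedness of $\min\{|A|,|B|\}$ for $n=1$ is listed as an open problem in \cite{CY25,TY}. For $k=2$ and $n=1$, He \cite[Proposition 6.1]{He26} has recently bounded the elements of $B$ polynomially in terms of three elements of $A$, assuming two statements from another preprint. We use none of these hypotheses.

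Our first theorem answers Question~\ref{q} completely.

\begin{thm}\label{thm:tuples}
For every nonzero integer $n$, we have
\[
\ell(2,n)=3\qquad\text{and}\qquad \ell(k,n)=2\quad\text{for all }k\geq3.
\]
More precisely, there is a constant $C_k$, depending only on $k$, with the following property. If $(A,B)$ has property $BD_k(n)$, with $|A|\geq3$ when $k=2$, then at most $C_k$ elements of $B$ exceed $(2|n|)^{C_k}$.
\end{thm}

If $A=\{a_1,\ldots,a_r\}$, then each $b\in B$ gives an integer point on the curve $(x_1^k-n)/a_1=\cdots=(x_r^k-n)/a_r$. The shape of the polynomial $x^k-n$ turns out to play no role. Our main result is a uniform version of Siegel's theorem for the curves
\begin{equation}\label{eq:curve}
\frac{f_1(x_1)}{a_1}=\frac{f_2(x_2)}{a_2}=\cdots=\frac{f_r(x_r)}{a_r}.
\end{equation}
If $f_i$ has degree $d_i$, then the smooth model of this curve has $d_1\cdots d_r/\lcm(d_1,\ldots,d_r)$ points at infinity.

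\begin{thm}\label{thm:main}
Let $d_1,\ldots,d_r$ be positive integers with $d_1\cdots d_r\geq3\lcm(d_1,\ldots,d_r)$. There is a constant $C$, depending only on $d_1,\ldots,d_r$, with the following property. Let $H\geq2$, and let $f_i\in\Z[X]$ have degree $d_i$, no repeated root, and coefficients of absolute value at most $H$. Let $a_1,\ldots,a_r$ be nonzero integers such that the curve \eqref{eq:curve} is irreducible over $\CC$. Then this curve has at most $C$ integer points with $\min_i|x_i|>H^C$. In particular, its total number of integer points is bounded independently of $a_1,\ldots,a_r$.
\end{thm}

Pell equations show that the number $3$ cannot be replaced by $2$. The irreducibility hypothesis is mild. For instance, when $r=2$ it fails for at most $(d_1-1)(d_2-1)$ values of $a_1/a_2$, by Lemma~\ref{lem:disjoint} below.

Bilu and Tichy \cite{BT00} determined when an equation $f(x)=g(y)$ has infinitely many solutions with bounded denominator. The point of Theorem~\ref{thm:main} is its uniformity. In genus at least two, a uniform bound would follow from Lang's conjecture, by work of Caporaso, Harris, and Mazur \cite{CHM}. The unconditional bound of Dimitrov, Gao, and Habegger \cite{DGH21} involves the Mordell--Weil rank. Even for the Thue equation $a_2x^k-a_1y^k=n(a_2-a_1)$ behind Question~\ref{q}, the general bound of Bombieri and Schmidt \cite{BS87} grows with the number of prime factors of the right-hand side.

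For a single polynomial we can check irreducibility, and we find that the values form a generalized multiplicative Sidon set.

\begin{thm}\label{thm:ratio}
Let $f\in\Z[X]$ have degree at least $3$ and no repeated root. There is a constant $C_f$ such that, for every rational number $\xi\neq0,\pm1$, the equation $f(x)=\xi f(y)$ has at most $C_f$ integer solutions.
\end{thm}

For example, for fixed $k\geq3$, every rational number other than $1$ has $O_k(1)$ representations as $\binom xk/\binom yk$ with integers $x,y\geq k$. Bounds on the number of representations of a ratio in restricted ranges are used by Hu and Yip \cite{HY26} in their work on a conjecture of Hajdu and S\'ark\"ozy. The multiplicative energy of $\{f(1),\ldots,f(N)\}$ was studied by Klurman, Shkredov, and Xu \cite{KSX} and by Wang and Xu \cite{WX}. Theorem~\ref{thm:ratio} gives the correct order of magnitude for every set of arguments, however sparse.

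\begin{cor}\label{cor:energy}
Let $f$ be as in Theorem~\ref{thm:ratio}, let $A\subseteq\Z$ be a finite set containing no root of $f$, and let $S$ be a finite set of nonzero rational numbers with $|S|\leq|A|$. Then $f(x)s=f(y)s'$ has $O_f(|A||S|)$ solutions with $x,y\in A$ and $s,s'\in S$. Consequently $|f(A)\cdot S|\gg_f|A||S|$, and in particular $|f(A)\cdot f(A)|\gg_f|A|^2$.
\end{cor}

Our proof is by compactness and gives no numerical value for the constants. In particular, it does not recover the explicit exponents of $|n|$ obtained in \cite{TY} under the ABC conjecture, and it gives no bound that is uniform in $n$.

We describe the proof for the equation $f(y)=af(x)$, with $d=\deg f$. Solutions for which $\log x$ is comparable to $\log a$, or larger, yield to familiar ideas: the determinant method of Bombieri and Pila \cite{BP89}, used at infinity as in the work of Corvaja and Zannier \cite{CZ02}, and the method of Roth \cite{R55}. The difficulty comes from solutions $(x_j,y_j)$ with $\log x_j=o(\log a)$. Here we reverse the roles and view $(a,y_1,\ldots,y_m)$ as one very large point on the curve $f(y_j)=ab_j$, where $b_j=f(x_j)$. Roth's method cannot exclude a single large point. However, the points at infinity of this curve are defined by the radicals $(b_j/b_1)^{1/d}$, and $b_j^{1/d}$ is the value at a large integer of the algebraic function $f(X)^{1/d}$, which is unramified at infinity. We build an auxiliary function in which $x_j$ is a constant in the equation of the curve and a variable in the radical. Each small solution then gains a factor $d$ in the dimension count, and costs a factor of at most $e=2.718\ldots$, which suffices as soon as $d\geq3$. The small solutions act like the anchors in the Thue--Siegel principle of Bombieri \cite{B82}. We package the argument as an inequality between field degrees, Proposition~\ref{prop:key}, which extends the method of Runge \cite{Runge} to integers of arbitrary relative sizes.

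\medskip

\textbf{Notation.} We write $\N$ for the set of positive integers. The height of a fraction in lowest terms is $h(p/q)=\log\max\{|p|,|q|\}$. For a nonzero integer polynomial $G$, we let $h(G)$ be the logarithm of the largest absolute value of a coefficient. For a multi-index $\nu$, we put $|\nu|=\sum\nu_i$ and $t^\nu=\prod t_i^{\nu_i}$. The asymptotic notation used in Sections~\ref{sec:prelim}--\ref{sec:main} is explained in Section~\ref{sec:conv}.

\textbf{Organization of the paper.} Section~\ref{sec:prelim} collects facts on algebraic functions, attaches a variety to a tuple of large integers, and proves a zero estimate. Section~\ref{sec:key} contains the degree inequality. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}, and deduce Theorems~\ref{thm:tuples} and~\ref{thm:ratio} and Corollary~\ref{cor:energy} in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

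\subsection{Asymptotic conventions}\label{sec:conv}
We shall derive a contradiction from a sequence of counterexamples indexed by $s\in\N$. To avoid passing repeatedly to subsequences, we fix a nonprincipal ultrafilter on $\N$, and say that a statement holds for \emph{almost all} $s$ if it holds on a member of the ultrafilter. Nonstandard arguments of this kind were applied to Siegel's theorem by Robinson and Roquette \cite{RR75}.

In Sections~\ref{sec:prelim}--\ref{sec:main}, every object may depend on $s$ unless it is called \emph{fixed}, and every assertion is meant for almost all $s$. We write $X\ll Y$ or $X=O(Y)$ if $|X|\leq CY$ for some fixed $C$, and $X=o(Y)$ if $|X|\leq\ep Y$ for each fixed $\ep>0$. A quantity is \emph{bounded} if it is $O(1)$, and $X\to\infty$ means $1=o(X)$. We use the following standard facts. A quantity with values in a fixed finite set is fixed, and a bounded real quantity has a limit. Hence two positive quantities satisfy exactly one of $X=o(Y)$, $X\asymp Y$, and $Y=o(X)$. Finally, given a field for each $s$, the sequences of their elements form a field, the \emph{ultraproduct}, once we identify sequences that agree for almost all $s$. We write ${}^*\Q$ for the ultraproduct of copies of $\Q$.

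\subsection{Two lemmas on algebraic functions}
The first lemma is a quantitative form of Eisenstein's theorem.

\begin{lem}\label{lem:eis}
Fix $N$. Let $\Phi\in\Z[T_1,\ldots,T_N,Y]$ have bounded degree, with $\Phi(0,0)=0$ and $c=\frac{\partial\Phi}{\partial Y}(0,0)\neq0$. Let $Y=\sum_{\nu\neq0}y_\nu T^\nu$ be the power series with $\Phi(T,Y)=0$. Then there is $q\in\N$ with $\log q\ll1+h(\Phi)$ such that $q^{|\nu|}y_\nu\in\Z$ and $|y_\nu|\leq q^{|\nu|}$ for all $\nu$.
\end{lem}
\begin{proof}
We have $c^{-2}\Phi(c^2T,cY)=Y-\Psi(T,Y)$, where $\Psi$ is an integer polynomial in the ideal $(T_1,\ldots,T_N,Y^2)$. Let $L-1$ be the sum of the absolute values of its coefficients. Iterating $Y\mapsto\Psi(T,Y)$ from $Y=0$ gives integer polynomials that converge formally to $c^{-1}Y(c^2T)$. By induction they are bounded by $1/L$ on the polydisc $|T_i|\leq L^{-2}$. By Cauchy's inequality, we may take $q=c^2L^2$.
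\end{proof}

\begin{lem}\label{lem:disjoint}
Two finite extensions of $\CC(z)$ with no common finite branch point are linearly disjoint over $\CC(z)$.
\end{lem}
\begin{proof}
An extension and its Galois closure have the same branch points. So the intersection of the two Galois closures is unramified over the affine line, and therefore equals $\CC(z)$.
\end{proof}

Recall that the finite branch points of $\CC(x)/\CC(f(x))$ are the critical values of the polynomial $f$. These are nonzero if $f$ has no repeated root.

\subsection{The locus of a tuple of integers}\label{sec:locus}
Fix $N$, and let $u_1,\ldots,u_N$ be positive integers with $u_i\to\infty$. We use coordinates $t=(t_1,\ldots,t_N)$, and consider the point
\[
P=(1/u_1,\ldots,1/u_N).
\]
Partition the indices into \emph{blocks}, placing $i$ and $j$ in the same block when $\log u_i\asymp\log u_j$. Taking limits of the ratios within each block, we choose \emph{weights}
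\[
h_i=(1+o(1))\log u_i
\]
such that $h_i/h_j$ is fixed whenever $i,j$ lie in one block. The \emph{weight} of the monomial $t^\nu$ is $\|\nu\|=\sum\nu_ih_i$. We order monomials by weight, breaking ties lexicographically. On the monomials in the variables of one block, this order is fixed.

For a block $\beta$, let $K_\beta$ be the set of $x\in{}^*\Q$ with $h(x)=o(h_i)$ for $i\in\beta$. This is a field, and it is algebraically closed in ${}^*\Q$ by the rational root test. Let $I_\beta\subseteq K_\beta[t_i:i\in\beta]$ be the ideal of polynomials vanishing at $P$, and let $\cG_\beta$ be its reduced Gr\"obner basis. Each member of $\cG_\beta$ is a sequence of rational polynomials of fixed degree. Thus, for each $s$, the sets $\cG_\beta$ together generate an ideal $I\subseteq\Q[t]$. We call its zero set $Z$ the \emph{locus} of $u_1,\ldots,u_N$. It contains $P$, and is a product with one factor for each block. Put
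\[
D=\sum_\beta\operatorname{trdeg}_{K_\beta}K_\beta(u_i:i\in\beta).
\]
Each $u_i$ is transcendental over the field of its block, so a block with one element contributes an affine line to $Z$.

\begin{lem}\label{lem:locus}
The following statements hold.
\begin{enumerate}[(a)]
\item The ideal $I$ remains prime over $\CC$, and $\dim Z=D$.
\item There is a fixed set $\cS\subseteq\Z_{\geq0}^N$ such that the monomials $t^\nu$ with $\nu\in\cS$ form a basis of $\Q[t]/I$. It is a finite disjoint union of orthants $\nu_0+\Z_{\geq0}^E$ with $E\subseteq\{1,\ldots,N\}$, and the largest value of $|E|$ is $D$.
\item Let $W>0$. Modulo $I$, each monomial of weight at most $W$ is a combination of basis monomials of weight at most $W$. All the coefficients that occur have absolute value at most $e^{o(W)}$, and they have a common denominator at most $e^{o(W)}$.
\item There is a fixed set $J$ of $D$ indices such that, for each block $\beta$, the $u_j$ with $j\in J\cap\beta$ are algebraically independent over $K_\beta$. For $i\in\beta\setminus J$, the ideal $I$ contains an integer polynomial $\Phi_i$ of bounded degree in $t_i$ and the $t_j$ with $j\in J\cap\beta$, such that $h(\Phi_i)=o(h_i)$ and $\frac{\partial\Phi_i}{\partial t_i}(P)\neq0$. The functions $T_j=t_j-1/u_j$ with $j\in J$ are local coordinates on $Z(\CC)$ at $P$.
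\end{enumerate}
\end{lem}
\begin{proof}
Since $K_\beta$ has characteristic zero and is algebraically closed in $K_\beta(u_i:i\in\beta)$, the ideal $I_\beta$ defines a geometrically integral variety. Let $R$ be a finitely generated $\Q$-subalgebra of $K_\beta$ containing the coefficients of $\cG_\beta$. As $R$ is finitely presented, evaluating its generators at $s$ gives a homomorphism $R\to\Q$ for almost all $s$. Any given nonzero element of $R$ has nonzero image for almost all $s$. In a family of finite presentation, the points of the base with geometrically integral fibre form a constructible set \cite[Th\'eor\`eme 9.7.7]{EGA}. Hence each factor of $Z$ is geometrically integral, and so is their product.

Buchberger's criterion consists of finitely many identities, so $\cG_\beta$ remains a Gr\"obner basis after evaluation at $s$. Different blocks involve different variables, so $\bigcup_\beta\cG_\beta$ is a Gr\"obner basis of $I$. Let $\cS$ consist of the exponents of the monomials that are divisible by none of its leading monomials. For a large fixed $M$, whether $\nu\in\cS$ depends only on the numbers $\min\{\nu_i,M\}$. This gives the decomposition into orthants. The leading monomials determine the dimension, both over $K_\beta$ and over $\Q$. This proves (a) and (b).

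For (c), it suffices to treat one block $\beta$. Perturbing its weights in the lexicographic direction, and then to rational ratios, we find fixed positive integer weights for which each leading monomial of $\cG_\beta$ is strictly heavier than the other monomials of its polynomial. A monomial of degree $p$ therefore reaches its normal form after $O(p)$ rounds of division, where each round reduces every reducible monomial once. No round increases the original weight. Each round multiplies the common denominator, and the sum of the absolute values of the coefficients, by at most $e^{o(h_i)}$, where $i\in\beta$. Since $p\ll W/h_i$, we obtain (c).

For (d), choose a transcendence basis in each block, and obtain $\Phi_i$ by clearing denominators in the minimal polynomial of $1/u_i$ over it. The equations $\Phi_i=0$ define a complex manifold of dimension $D$ near $P$, with coordinates $T_j$. It contains the germ of $Z(\CC)$ at $P$, which also has dimension $D$, so the two coincide.
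\end{proof}

\subsection{A zero estimate}
We keep the notation of Lemma~\ref{lem:locus}. The \emph{index} $\ind G$ of a nonzero power series $G$ in the $T_j$ is the least weight $\|\nu\|$ of a monomial $T^\nu$ that occurs in it. The next lemma is a qualitative form of Roth's lemma \cite{R55} and of the product theorem of Faltings \cite{F91}. In this form it has a short proof.

\begin{lem}\label{lem:zero}
There do not exist $W>0$ and a nonzero $G\in\Z[t_j:j\in J]$ with
\[
\deg_{t_j}G\ll W/h_j\quad(j\in J),\qquad h(G)=o(W),\qquad \ind G\gg W.
\]
\end{lem}
\begin{proof}
Take a counterexample involving as few variables as possible. Put $\wdeg G=\sum_jh_j\deg_{t_j}G$, so that $\ind G\leq\wdeg G$. Let $\mathrm m(G)\geq0$ be the logarithmic Mahler measure. By \cite[Section 1.6]{BG06}, we have $|\mathrm m(G)-h(G)|\leq\sum_j\deg_{t_j}G=o(\wdeg G)$. Thus there are a fixed $c\in(0,1)$ and $\Gamma\to\infty$ with
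\[
\ind G\geq2c\wdeg G+\Gamma\,\mathrm m(G).
\]
The three functions $\ind$, $\wdeg$, and $\mathrm m$ are additive on products. So some nonconstant irreducible factor of $G$ satisfies the same inequality. Replace $G$ by this factor and $W$ by its weighted degree. Then $G$ is irreducible, $W=\wdeg G$, $\ind G\geq2cW$, and $h(G)=o(W)$.

Among the variables occurring in $G$, let $t_1$, say, have the least weight. Suppose that $W\ll h_1$. Then all these variables lie in one block $\beta$, the degree of $G$ is bounded, and its coefficients lie in $K_\beta$. Since $G(P)=0$, this contradicts the choice of $J$.

Hence $h_1=o(W)$, and both $G$ and $G'=\partial G/\partial t_1$ have index at least $cW$. Let $p=\deg_{t_1}G$, and let $R$ be the resultant of $G$ and $G'$ with respect to $t_1$. It is nonzero because $G$ is irreducible. The Sylvester determinant gives $\deg_{t_j}R\ll pW/h_j$ and $h(R)=o(pW)$. We may also compute this determinant in the basis $T_1^\mu$, where $0\leq\mu\leq2p-2$. The nonzero entries of column $\mu$ then have index at least $cW-\mu h_1$. As $ph_1\leq W$, this is at least $cW/2$ whenever $\mu\leq cp/2$, and there are at least $cp/2$ such columns. Therefore $\ind R\geq c^2pW/4$. So $R$ is a counterexample in fewer variables, with $pW$ in place of $W$. This is a contradiction.
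\end{proof}

\section{A degree inequality for algebraic functions with rational values}\label{sec:key}

We keep the notation of Section~\ref{sec:locus}. Call a power series $\sum c_\nu t^\nu\in\Q[[t]]$ \emph{moderate} if there are $q_0,q_1,\ldots,q_N\in\N$ such that
\begin{equation}\label{eq:series}
q_0q^\nu c_\nu\in\Z\quad\text{and}\quad|c_\nu|\leq q_0q^\nu\qquad\text{for all }\nu,
\end{equation}
where $q^\nu=q_1^{\nu_1}\cdots q_N^{\nu_N}$, and $\log q_i\ll h_i$ for $1\leq i\leq N$. Call it \emph{negligible} if we can even take $\log q_i=o(h_i)$ for $1\leq i\leq N$. No condition is imposed on $q_0$. Each of the two classes contains all rational polynomials and is closed under sums and products, as one sees by using the constants $2q_iq_i'$. A negligible series converges on the polydisc $|t_i|\leq2/u_i$, which is a neighbourhood of $P$.

All the fields below are subfields of the ultraproduct of the fields of meromorphic germs on $Z(\CC)$ at $P$. We write $\Q(Z)$ for the ultraproduct of the function fields of $Z$ over $\Q$. Let $\cE$ be the fraction field of the ring of restrictions of negligible series. It contains $\Q(Z)$.

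A holomorphic germ $\phi$ on $\CC^N$ at $P$ is \emph{admissible} if it satisfies a monic equation of bounded degree over $\Q[t_1^{\pm1},\ldots,t_N^{\pm1}]$, and its Taylor series at $P$ is moderate. In particular, $\phi(P)$ is rational. Products of admissible germs are admissible. Thus $\cE$ is defined through expansions at the origin, and admissibility through expansions at $P$. The following proposition compares the two.

\begin{prop}\label{prop:key}
Let $\cF$ be generated over $\Q(Z)$ by the restrictions of a fixed number of admissible germs. Then
\[
[\cF:\Q(Z)]\leq\frac{N^D}{D!}\,[\cF\cE:\cE]\leq e^N[\cF\cE:\cE].
\]
\end{prop}

For $N=1$, this is a form of Runge's theorem.

\begin{proof}
Put $\Delta=[\cF:\Q(Z)]$ and $\delta=[\cF\cE:\cE]$. Suppose that the first inequality fails, and fix $\gamma\in(0,1)$ with
\begin{equation}\label{eq:gamma}
\Delta(\gamma/N)^D>\delta/D!.
\end{equation}
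Choose a basis $\phi_1,\ldots,\phi_\Delta$ of $\cF$ over $\Q(Z)$ consisting of products of the generators. These germs are admissible, and they span $\cF\cE$ over $\cE$. We may assume that $\phi_1,\ldots,\phi_\delta$ form a basis over $\cE$. Clearing denominators, we find negligible series $\sigma$ and $S_{\alpha\kappa}$, with $\sigma$ nonzero on the germ of $Z$, such that
\begin{equation}\label{eq:span}
\sigma\phi_\alpha=\sum_{\kappa=1}^\delta S_{\alpha\kappa}\phi_\kappa\quad\text{on }Z\qquad(1\leq\alpha\leq\Delta).
\end{equation}

We now choose a parameter $W$ that is very large for each $s$. Finitely many quantities below, such as the constants $q_0$ and the product $h_1\cdots h_N$, depend on $s$ but not on $W$. We take $W$ so large that all of them are $o(W)$. Put $L_i=\lfloor\gamma W/(Nh_i)\rfloor$, so that
\begin{equation}\label{eq:den}
\prod_iu_i^{L_i}\leq e^{\gamma W+o(W)}.
\end{equation}
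Our auxiliary function is
\[
F=\sum_{\alpha=1}^\Delta A_\alpha(t)\phi_\alpha,
\]
where each $A_\alpha$ is an integer combination of the monomials $t^\nu$ with $\nu\in\cS$ and $\nu_i\leq L_i$ for all $i$. By Lemma~\ref{lem:locus}, $F$ is nonzero on $Z$ unless every $A_\alpha$ is zero. By equation~\eqref{eq:span}, on $Z$ we have
\begin{equation}\label{eq:R}
\sigma F=\sum_{\kappa=1}^\delta R_\kappa\phi_\kappa,\qquad\text{where }R_\kappa=\sum_\alpha A_\alpha S_{\alpha\kappa}\in\Q[[t]].
\end{equation}

\begin{claim}\label{cl:siegel}
We can choose the $A_\alpha$, not all zero, with coefficients of absolute value at most $e^{o(W)}$, such that $|R_\kappa|\leq e^{-W+o(W)}$ at all points of $Z(\CC)$ in the polydisc $|t_i|\leq2/u_i$.
\end{claim}
\begin{poc}
We require that, for each $\kappa$, the sum of the terms of $R_\kappa$ of weight at most $W$ lies in $I$. Let
\[
V=W^D\sum_E\prod_{i\in E}h_i^{-1},
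\]
where the sum runs over the orthants in Lemma~\ref{lem:locus}(b) with $|E|=D$. The smaller orthants contribute $O(W^{D-1})=o(V)$ to the following counts. There are $(1+o(1))\Delta(\gamma/N)^DV$ unknowns. By Lemma~\ref{lem:locus}(c), our requirement amounts to one linear equation for each $\kappa$ and each $\nu\in\cS$ with $\|\nu\|\leq W$. So there are $(1+o(1))\delta V/D!$ equations. By inequality~\eqref{eq:gamma}, the unknowns outnumber the equations by a fixed factor greater than $1$.

The terms of weight at most $W$ in the series $S_{\alpha\kappa}$ have coefficients of size at most $e^{o(W)}$, with a common denominator at most $e^{o(W)}$. By Lemma~\ref{lem:locus}(c) again, the equations can be written with integer coefficients of size at most $e^{o(W)}$. Siegel's lemma \cite[Section 2.9]{BG06} gives a nonzero integer solution of size at most $e^{o(W)}$.

On $Z$, only the terms of $R_\kappa$ of weight greater than $W$ remain. Let $q_1,\ldots,q_N$ be common constants in \eqref{eq:series} for the negligible series $S_{\alpha\kappa}$. Then $4q_i/u_i\leq e^{-(1-o(1))h_i}$, so at the points in question
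\[
|R_\kappa|\leq e^{o(W)}\sum_{\|\nu\|>W}2^{-|\nu|}\prod_i(4q_i/u_i)^{\nu_i}\leq e^{-W+o(W)}.\qedhere
\]
\end{poc}

\begin{claim}\label{cl:index}
As a power series in the local coordinates $T_j$ on $Z$, the function $F$ has rational coefficients and satisfies $\ind F\gg W$.
\end{claim}
\begin{poc}
For $i\notin J$, translate $\Phi_i$ to $P$ and clear denominators. The result has height $O(h_i)$. Lemma~\ref{lem:eis} expresses $t_i-1/u_i$ as a series without constant term in the $T_j$ of the same block, with a constant $q$ satisfying $\log q\ll h_i$. Substitute these series into the moderate Taylor series of the $\phi_\alpha$. We obtain positive integers $Q_0$ and $Q_j$ $(j\in J)$, independent of $W$ and with $\log Q_j\ll h_j$ for $j\in J$, such that:
\begin{enumerate}[(i)]
\item after the substitution $T_j\mapsto Q_jT_j$, the series $u_it_i$ and $Q_0\phi_\alpha$ have integer coefficients;
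\item on the polydisc $|T_j|\leq1/Q_j$, the series converge, $|t_i|\leq2/u_i$, and $|\phi_\alpha|\leq Q_0$.
\end{enumerate}
Indeed, we may take for $Q_j$ a large fixed multiple of the product, over all $i$ in the block of $j$, of the integers $u_i$, the constants $q$ just obtained, and the constants $q_i$ of the $\phi_\alpha$.

By (ii), equation~\eqref{eq:R}, and Claim~\ref{cl:siegel}, we have $|\sigma F|\leq e^{-W+o(W)}$ on this polydisc. Let $cT^\nu$ and $c'T^{\nu'}$ be the least nonzero terms of $F$ and $\sigma$ in our monomial order. Then $cc'T^{\nu+\nu'}$ is a term of $\sigma F$. Since $c'$ and $\nu'$ do not depend on $W$, Cauchy's inequality gives
\[
|c|\leq e^{-W+o(W)}Q^\nu,\qquad\text{where }Q^\nu=\prod_{j\in J}Q_j^{\nu_j}.
\]
On the other hand, (i) shows that $cQ_0Q^\nu\prod_iu_i^{L_i}$ is a nonzero integer. By inequality~\eqref{eq:den}, we conclude that
\[
(1-\gamma-o(1))W\leq2\log Q^\nu\ll\|\nu\|=\ind F.\qedhere
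\]
\end{poc}

It remains to pass from $F$ to a polynomial. Write $t_J=(t_j)_{j\in J}$. For $i\notin J$, let $\Lambda_i\in\Z[t_J]$ be the leading coefficient of $\Phi_i$ as a polynomial in $t_i$. Then $\Lambda_it_i$ is integral over $\Z[t_J]$ as a function on $Z$. Choose a nonzero $\Lambda_0\in\Z[t_J]$, independent of $W$, such that all the $\Lambda_0\phi_\alpha$ are integral over $\Z[t_J]$. Then
\[
F^*=\Lambda_0F\prod_{i\notin J}\Lambda_i^{L_i}
\]
is nonzero and integral over $\Z[t_J]$. For each $s$, the functions $t_i$ and $\phi_\alpha$ on $Z$ generate an extension of $\Q(t_J)$ of bounded degree. Let $G\in\Z[t_J]\setminus\{0\}$ be the norm of $F^*$ from this extension.

Write $\langle z\rangle=\max\{1,|z|\}$, and let $t_J$ be a general complex point. If $i\in\beta\setminus J$, then $\Lambda_i$ and all conjugates of $\Lambda_it_i$ have absolute value at most $e^{o(h_i)}\prod_{j\in J\cap\beta}\langle t_j\rangle^{O(1)}$. All conjugates of the $\Lambda_0\phi_\alpha$ are at most $M\prod_j\langle t_j\rangle^M$, for some $M$ independent of $W$. Therefore
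\[
|G(t_J)|\leq e^{o(W)}\prod_{j\in J}\langle t_j\rangle^{O(W/h_j)}.
\]
It follows that $\deg_{t_j}G\ll W/h_j$ and $h(G)=o(W)$. Finally, $G/F^*$ is integral over $\Z[t_J]$, and it lies in the fraction field of the integrally closed ring $\Q[[T_j:j\in J]]$. So it is a power series, and Claim~\ref{cl:index} gives $\ind G\geq\ind F\gg W$. This contradicts Lemma~\ref{lem:zero}.
\end{proof}

\section{Uniform bounds on integer points: proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Reductions}
If any two of the $d_i$ have greatest common divisor at most $2$, and at most two of them are even, then $d_1\cdots d_r\leq2\lcm(d_1,\ldots,d_r)$. So either two of the degrees have greatest common divisor at least $3$, or three of them are even. Projection to these coordinates maps \eqref{eq:curve} onto a curve of the same form, which is again irreducible, and the fibres have at most $d_1\cdots d_r$ points. Thus we may assume that
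\[
r=2\text{ and }\gcd(d_1,d_2)\geq3,\qquad\text{or}\qquad r=3\text{ and }d_1,d_2,d_3\text{ are even}.
\]
Put $\Pi=d_1\cdots d_r$ and $\lambda=\lcm(d_1,\ldots,d_r)$. In both cases $\Pi\geq3\lambda$. Let $b$ denote the common value in \eqref{eq:curve}. Irreducibility means that the function field of the curve has degree $\Pi$ over $\CC(b)$.

Suppose that the theorem fails for these fixed degrees. Then for each $s$ there is a curve \eqref{eq:curve} with more than $s$ integer points satisfying $\min_i|x_i|>H^s$. After changing signs of the $x_i$, $f_i$, and $a_i$, we may assume that each $f_i$ has positive leading coefficient $c_i$, and that at least $s/8$ of the points have positive coordinates. At these points $f_i(x_i)>0$. So we may also assume that $0<a_1\leq\cdots\leq a_r$ and $\gcd(a_1,\ldots,a_r)=1$. Then $b$ is a positive integer at each of these points.

Let $\Omega$ be the set of numbers $\kappa/a_i$, where $1\leq i\leq r$ and $\kappa$ is a critical value of $f_i$. It is a nonempty set of bounded size, and $0\notin\Omega$. Each value of $b$ occurs at most $\Pi$ times, and $\Omega/b$ meets $\Omega/b'$ for at most $|\Omega|^2$ values of $b'$. So we can keep $M\to\infty$ of the points, for which the sets $\Omega/b$ are pairwise disjoint.

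Sort these points according to the interval $[(5/4)^p,(5/4)^{p+1})$ containing $\log(a_1b)$. If some interval receives at least $\sqrt M$ points, keep those. Otherwise at least $\sqrt M$ intervals are occupied, and we keep one point from every $\lfloor M^{1/4}\rfloor$-th occupied interval. Number the remaining points by increasing $b$. For each fixed $j\in\N$, we now have positive integers $b_j$ and $x_{ij}$ with
\[
f_i(x_{ij})=a_ib_j,\qquad\log x_{ij}\asymp\log(a_ib_j),\qquad\log H=o(\eta_j),\quad\text{where }\eta_j=\log(a_1b_j).
\]
Moreover,
\begin{equation}\label{eq:Omega}
\text{the sets }\Omega/b_j\text{ are pairwise disjoint},
\end{equation}
and the solutions are of one of the following two kinds:
\begin{itemize}
\item \emph{clustered}: there is $X$ such that $X\leq a_1b_j\leq X^{5/4}$ for all $j$;
\item \emph{separated}: $\eta_j=o(\eta_{j+1})$ for all $j$.
\end{itemize}
All these properties persist if we pass to an infinite set of indices $j$.

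By Lemma~\ref{lem:eis}, there is a series $\psi_i\in\Q[[T]]$ with $\psi_i(0)=1$ and $T^{d_i}f_i(\psi_i/T)=c_i$, whose constant $q$ satisfies $\log q\ll\log H$. Since $f_i$ is increasing beyond $H^{O(1)}$, we have
\begin{equation}\label{eq:puiseux}
x_{ij}=z\psi_i(1/z),\qquad\text{where }z=(a_ib_j/c_i)^{1/d_i}>0.
\end{equation}

We shall apply Proposition~\ref{prop:key} to several tuples of integers. When $a_i$ or $b_j$ is a member of the tuple, we write $\ba_i$ or $\bb_j$ for the reciprocal of the corresponding coordinate. Thus $\ba_i(P)=a_i$ and $\bb_j(P)=b_j$. Bold letters always denote functions, while $a_i$ and $b_j$ remain constants. All roots are chosen to be positive at $P$.

\begin{lem}\label{lem:branch}
Let $\bw$ be one of $\ba_i\bb_j$, $a_i\bb_j$, and $\ba_ib_j$. Suppose that its variables lie in one block $\beta$, that its constant factor lies in $K_\beta$, and that $\log H=o(h_p)$ for $p\in\beta$. Then the germ $\bx$ defined by $f_i(\bx)=\bw$ and $\bx(P)=x_{ij}$ is admissible, and it lies in $\cE\big((\bw/c_i)^{1/d_i}\big)$.
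\end{lem}
\begin{proof}
We have $f_i'(x_{ij})\neq0$. After translating the equation $f_i(\bx)=\bw$ to $(P,x_{ij})$ and clearing denominators, it has height $O(h_p)$. So $\bx$ is admissible by Lemma~\ref{lem:eis}. Put $\bz=(\bw/c_i)^{1/d_i}$. Grouping the terms of $\psi_i$ by their exponents modulo $d_i$, we obtain from \eqref{eq:puiseux} that
\[
\bx=\bz\psi_i(1/\bz)=\sum_{\mu=0}^{d_i-1}\bz^{1-\mu}\psi_{i\mu}(c_i/\bw).
\]
Here $c_i/\bw$ is a monomial in the variables of $\beta$ with coefficient in $K_\beta$. So each $\psi_{i\mu}(c_i/\bw)$ is a negligible series.
\end{proof}

\subsection{Solutions that are not small}

\begin{lem}\label{lem:large}
We have $\eta_j=o(\log a_r)$ for all but finitely many $j$.
\end{lem}
\begin{proof}
Otherwise we may assume that $\log a_r\ll\eta_j$ for all $j$. We consider the two kinds of solutions in turn.

(1) The solutions are clustered. Then $\log a_r\ll\log X$ and $\log H=o(\log X)$. Fix a large integer $L$, and consider the $U=L\Pi$ monomials
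\[
b^{\mu_0}x_1^{\mu_1}\cdots x_r^{\mu_r}\qquad(0\leq\mu_0<L,\quad0\leq\mu_i<d_i).
\]
They are linearly independent on the curve, since it is irreducible. Let $\Theta\in\Z$ be the determinant of their values at any $U$ of our solutions.

By \eqref{eq:puiseux}, all the solutions lie on one branch at infinity, with parameter $\tau=(a_1b)^{-1/\lambda}$. On this branch $x_i=z_i\psi_i(1/z_i)$, where $1/z_i=(a_1c_i/a_i)^{1/d_i}\tau^{\lambda/d_i}$. Since $a_1\leq a_i$, there is a radius $\rho\leq1$ with $\log(1/\rho)\ll\log H$ such that $\tau^\lambda x_i$ is holomorphic and bounded by $2a_r$ on $|\tau|\leq\rho$. Also, $\tau^\lambda b=1/a_1\leq1$. Put $d=d_1+\cdots+d_r$. Then our monomials have the form $\tau^{-\lambda(L+d)}g_\mu(\tau)$, where $|g_\mu|\leq(2a_r)^d$ on this disc.

Let $\tau_j\leq X^{-1/\lambda}$ be the parameters of the chosen solutions. The function $\zeta\mapsto\det(g_\mu(\zeta\tau_j))$ is holomorphic on $|\zeta|\leq\rho X^{1/\lambda}$, and it vanishes to order at least $U(U-1)/2$ at $0$. Schwarz's lemma gives
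\[
|\Theta|\leq X^{5(L+d)U/4}\,U!\,(2a_r)^{dU}\big(\rho X^{1/\lambda}\big)^{-U(U-1)/2}.
\]
The logarithm of the right-hand side, divided by $U\log X$, is at most
\[
\frac{5L}4-\frac{L\Pi}{2\lambda}+O(1)\leq-\frac L4+O(1),
\]
with an implied constant independent of $L$. Thus $\Theta=0$ if $L$ is large enough. Consequently, for each fixed $m$, some nonzero combination of the monomials vanishes at the first $m$ solutions. Its norm to $\CC(b)$ is a nonzero polynomial of degree at most $\Pi(L+r)$, which vanishes at the distinct numbers $b_1,\ldots,b_m$. This is impossible for $m>\Pi(L+r)$.

(2) The solutions are separated. After discarding the first one, we have $\log a_r=o(\eta_j)$ and $\log b_j\asymp\eta_j$ for all $j$. Fix $m$, and consider the tuple $b_1,\ldots,b_m$. Each block has one element, so $Z$ is affine $m$-space. Let $\cF$ be generated by the germs $\bx_{ij}$ with $f_i(\bx_{ij})=a_i\bb_j$ and $\bx_{ij}(P)=x_{ij}$. Since the curve is irreducible, $[\cF:\Q(Z)]=\Pi^m$. By Lemma~\ref{lem:branch}, the field $\cF\cE$ is contained in the extension of $\cE$ generated by the $(a_i/c_i)^{1/d_i}$ and the $\bb_j^{1/\lambda}$, which has degree at most $\Pi\lambda^m$. Proposition~\ref{prop:key} gives $3^m\leq(\Pi/\lambda)^m\leq\Pi e^m$, which is false for large $m$.
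\end{proof}

From now on we may assume that
\begin{equation}\label{eq:small}
\eta_j=o(\log a_r)\qquad\text{for all }j.
\end{equation}

\subsection{Small solutions}
The next lemma is the central step of the proof.

\begin{lem}\label{lem:anchor}
Let $g=\gcd(d_1,d_r)$. Fix $m$, and let $D_m$ be the dimension of the locus of $x_{11},\ldots,x_{1m}$. Then
\[
g^{m-1}\leq\frac{(m+1)^{D_m+1}}{(D_m+1)!}\leq e^{m+1}.
\]
\end{lem}
\begin{proof}
Consider the tuple $a_r,x_{11},\ldots,x_{1m}$, with coordinates $t_0,t_1,\ldots,t_m$. By \eqref{eq:small}, the integer $a_r$ is alone in its block, and the $b_j$ lie in the field of that block. So $Z=\mathbb A^1\times Z'$, where $\dim Z'=D_m$. For $1\leq j\leq m$, define germs $\bv_j$ and $\by_j$ by
\[
\bv_j^{\,g}=\frac{f_1(1/t_j)}{a_1b_j},\quad\bv_j(P)=1,\qquad\qquad f_r(\by_j)=\ba_rb_j,\quad\by_j(P)=x_{rj}.
\]
The germ $\bv_j$ is admissible by Lemma~\ref{lem:eis}, because $\log(a_1b_j)\ll\log x_{1j}$. The germ $\by_j$ is admissible by Lemma~\ref{lem:branch}. Put
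\[
\cF_0=\Q(Z)(\bv_1,\ldots,\bv_m),\qquad\cF=\cF_0(\by_1,\ldots,\by_m).
\]
Since $[\cF_0\cE:\cE]\leq[\cF_0:\Q(Z)]$, Proposition~\ref{prop:key} implies that
\begin{equation}\label{eq:rel}
[\cF:\cF_0]\leq\frac{(m+1)^{D_m+1}}{(D_m+1)!}\,[\cF\cE:\cF_0\cE].
\end{equation}

We first compute the left-hand side. The finite branch points of $\CC(\by_j)/\CC(\ba_r)$ lie in $a_r\Omega/b_j$. By \eqref{eq:Omega} and Lemma~\ref{lem:disjoint}, the products $\prod_j\by_j^{\mu_j}$ with $0\leq\mu_j<d_r$ are linearly independent over $\CC(t_0)$. The field $\cF_0$ is generated by $t_0$ and by germs on $Z'$. A nontrivial linear relation over $\cF_0$, evaluated at a general point of the germ of $Z'$, would therefore give one over $\CC(t_0)$. Hence $[\cF:\cF_0]=d_r^m$.

We now bound the right-hand side. By Lemma~\ref{lem:eis}, the series $w(t_j)=\big(t_j^{d_1}f_1(1/t_j)/c_1\big)^{1/g}$ is negligible. Since $g$ divides $d_1$ and
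\[
\bv_j=\Big(\frac{c_1}{a_1b_j}\Big)^{1/g}t_j^{-d_1/g}w(t_j),
\]
the constant $(b_j/b_1)^{1/g}$ lies in $\cF_0\cE$. By Lemma~\ref{lem:branch}, we have $\by_j\in\cE(\bz_j)$, where $\bz_j=(\ba_rb_j/c_r)^{1/d_r}$. Now $\bz_1$ has degree at most $d_r$ over $\cF_0\cE$. Each $\bz_j/\bz_1$ has degree at most $d_r/g$, since its $(d_r/g)$-th power is $(b_j/b_1)^{1/g}$. Hence $[\cF\cE:\cF_0\cE]\leq d_r^m/g^{m-1}$, and the lemma follows from inequality~\eqref{eq:rel}.
\end{proof}

If $r=2$, then $g\geq3>e$, and Lemma~\ref{lem:anchor} gives a contradiction for large $m$. This completes the proof in that case.

\subsection{Three polynomials of even degree}
Now let $r=3$. Here $g\geq2$, so Lemma~\ref{lem:anchor} shows that
\begin{equation}\label{eq:unbounded}
\sup_mD_m=\infty,
\end{equation}
and this remains true for every infinite set of indices. Passing to such a set, we may assume that one of the following two cases holds.

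\medskip

\textbf{Case 1: $\log a_2\ll\log b_j$ for all $j$.} Then $\log b_j\asymp\eta_j$. Fix a large $m$. We first choose $m$ solutions and a set $E\subseteq\{1,2\}$.

If the solutions are separated, discard the first one, keep the next $m$, and put $E=\emptyset$. Suppose that they are clustered. Let $E$ consist of those $i\in\{1,2\}$ with $\log a_i\asymp\log X$, and let $K\subseteq{}^*\Q$ be the field of elements of height $o(\log X)$. By \eqref{eq:unbounded}, the $x_{1j}$ generate a field of infinite transcendence degree over $K$. Each $x_{1j}$ is algebraic over $K(a_1,b_j)$. So, after renumbering, $b_1,\ldots,b_m$ are algebraically independent over $K(a_1,a_2)$.

Consider the tuple consisting of the $a_i$ with $i\in E$, together with $a_3,b_1,\ldots,b_m$. It has at most $m+3$ members. By \eqref{eq:small} and the choices above, its locus is $Z=Z_0\times\mathbb A^{m+1}$, where $Z_0$ is the locus of the $a_i$ with $i\in E$ (a point if $E=\emptyset$). For $i\in\{1,2\}\setminus E$, we have $\log a_i=o(\log b_j)$, and we let $\ba_i$ be the constant $a_i$. Let $\cF$ be generated by the germs defined by
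\[
f_1(\bx_{1j})=\ba_1\bb_j,\qquad f_2(\bx_{2j})=\ba_2\bb_j,\qquad f_3(\bx_{3j})=\ba_3b_j,\qquad\bv_j^{\,d_3}=\bb_j/b_j,
\]
with $\bx_{ij}(P)=x_{ij}$ and $\bv_j(P)=1$. They are admissible by Lemmas~\ref{lem:branch} and~\ref{lem:eis}.

We show that $[\cF:\Q(Z)]=(\Pi d_3)^m$. First restrict to the fibre $\ba_1=a_1$, $\ba_2=a_2$. There $\bx_{1j}$ and $\bx_{2j}$ generate an extension of $\CC(\bb_j)$ of degree $d_1d_2$, by irreducibility, and it is unramified above $0$. By Lemma~\ref{lem:disjoint}, adjoining $\bv_j$ raises the degree to $\Pi$. By \eqref{eq:Omega}, the $\bx_{3j}$ generate an extension of $\CC(\ba_3)$ of degree $d_3^m$. These $m+1$ extensions involve separate variables. So the $(\Pi d_3)^m$ monomials of degree less than $d_i$ in each $\bx_{ij}$, and less than $d_3$ in each $\bv_j$, are linearly independent over the rational functions on the fibre. Suppose that they satisfy a nontrivial relation on $Z$ with polynomial coefficients. Expand these coefficients in local coordinates on $Z_0$, and extract a monomial in these coordinates of least degree that occurs. This gives a nontrivial relation on the fibre, which is impossible.

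By Lemma~\ref{lem:branch}, the field $\cF\cE$ is contained in the extension of $\cE$ generated by
\[
(\ba_i/c_i)^{1/d_i}\quad(1\leq i\leq3),\qquad\bb_j^{1/\lambda},\ \ b_j^{1/d_3}\quad(1\leq j\leq m).
\]
Its degree is at most $\Pi(\lambda d_3)^m$. Proposition~\ref{prop:key} gives $3^m\leq(\Pi/\lambda)^m\leq\Pi e^{m+3}$, which is false for large $m$.

\medskip

\textbf{Case 2: $\log b_j=o(\log a_2)$ for all $j$.} Then $\log H=o(\log a_2)$ as well. Consider the tuple $a_2,a_3$. Its locus $Z$ is either the plane, or a curve of bounded degree on which $\ba_2$ and $\ba_3$ are both nonconstant. For $i\in\{2,3\}$, define $\bx_{ij}$ by $f_i(\bx_{ij})=\ba_ib_j$ and $\bx_{ij}(P)=x_{ij}$.

\begin{claim}\label{cl:full}
For each fixed $m$, there are $m$ indices $j$ for which the germs $\bx_{2j}$ and $\bx_{3j}$ together generate an extension of $\CC(Z)$ of degree $(d_2d_3)^m$.
\end{claim}
\begin{poc}
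If $Z$ is the plane, this follows from \eqref{eq:Omega} and Lemma~\ref{lem:disjoint}, applied in each variable separately.

Suppose that $Z$ is a curve on which $\ba_2/\ba_3$ is constant. Then $\CC(Z)=\CC(\by)$, where $\ba_i=a_i\by$. For each $j$, the equations $f_i(\bx_{ij})=a_ib_j\by$ define an extension of degree $d_2d_3$, by irreducibility. Its finite branch points lie in $\Omega/b_j$. Again \eqref{eq:Omega} and Lemma~\ref{lem:disjoint} apply.

Finally, suppose that $Z$ is a curve on which $\ba_2/\ba_3$ is nonconstant. We choose the indices one at a time. Let $L$ be the extension of $\CC(Z)$ generated so far. Let $\Sigma$ be the set of places of $L$ that are ramified over $\CC(\ba_2)$ or $\CC(\ba_3)$, or are poles of $\ba_2$, or at which $\ba_2/\ba_3$ is the ratio of a critical value of $f_2$ to a critical value of $f_3$. This set has bounded size. The critical values are nonzero and the $b_j$ are distinct. So, among a bounded number of new indices, there is an index $j$ such that, for $i=2,3$, the function $\ba_ib_j$ takes no critical value of $f_i$ on $\Sigma$. We may take $j$ to be fixed.

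Lemma~\ref{lem:disjoint}, applied over $\CC(\ba_2)$, gives $[L(\bx_{2j}):L]=d_2$. A place of $L$ that ramifies in $L(\bx_{2j})$ is either a pole of $\ba_2$, or a place at which $\ba_2b_j$ is a critical value of $f_2$. If $\ba_3b_j$ were a critical value of $f_3$ at such a place, then the place would belong to $\Sigma$, contrary to the choice of $j$. So $L(\bx_{2j})$ and $\CC(\bx_{3j})$ have no common finite branch point over $\CC(\ba_3)$. By Lemma~\ref{lem:disjoint}, adjoining $\bx_{3j}$ multiplies the degree by $d_3$.
\end{poc}

Let $\cF$ be generated over $\Q(Z)$ by the germs in Claim~\ref{cl:full}, and put $\lambda'=\lcm(d_2,d_3)\leq d_2d_3/2$. By Lemma~\ref{lem:branch}, these germs are admissible, and they lie in the extension of $\cE$ generated by $(\ba_2/c_2)^{1/d_2}$, $(\ba_3/c_3)^{1/d_3}$, and the $m$ constants $b_j^{1/\lambda'}$. Proposition~\ref{prop:key} gives
\[
(d_2d_3)^m\leq e^2d_2d_3(d_2d_3/2)^m,
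\]
which is false for large $m$. This completes the proof of Theorem~\ref{thm:main}, except for its last sentence. That sentence follows because at most $d_1\cdots d_r$ points of the curve have a given $i$-th coordinate. \qed

\section{Bounds on bipartite Diophantine tuples and on ratios}\label{sec:app}

In this section we return to ordinary integers and to the usual asymptotic notation.

\begin{proof}[Proof of Theorem~\ref{thm:tuples}]
Let $r=3$ if $k=2$, and $r=2$ otherwise. Choose distinct $a_1,\ldots,a_r\in A$, and put $f_i=X^k-n$ and $H=2|n|$. The extension of $\CC(b)$ defined by $x_i^k=a_ib+n$ has $-n/a_i$ as its only finite branch point. By Lemma~\ref{lem:disjoint}, the curve \eqref{eq:curve} is irreducible. Since $k^r\geq3k$, Theorem~\ref{thm:main} applies, with a constant $C$ depending only on $k$. Each $b\in B$ with $b>H^{kC+1}$ gives an integer point with $\min_i|x_i|>H^C$, so there are at most $C$ such elements. This proves the second assertion, with $C_k=kC+1$, and hence the upper bounds on $\ell(k,n)$.

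It remains to show that $\ell(2,n)>2$, which is a familiar consequence of the theory of Pell equations. Take a large integer $x$, and put $y=x+1$, $a_1=x^2-n$, and $a_2=y^2-n$. Then $a_1a_2=(xy-n)^2-n$ is not a square. For each of the infinitely many positive solutions of $U^2-a_1a_2V^2=1$, put $X=xU+a_1yV$ and $Y=yU+a_2xV$. Then
\[
a_2X^2-a_1Y^2=a_2x^2-a_1y^2=n(a_2-a_1),\qquad X^2\equiv x^2\equiv n\pmod{a_1}.
\]
So $b=(X^2-n)/a_1$ is a positive integer with $a_1b+n=X^2$ and $a_2b+n=Y^2$. We obtain infinitely many such $b$.
\end{proof}

For Theorem~\ref{thm:ratio}, we need to check irreducibility.

\begin{lem}\label{lem:irr}
Let $f\in\CC[X]$ be nonconstant and have no repeated root. If $|\xi|\neq0,1$, then $f(X)-\xi f(Y)$ is irreducible over $\CC$.
\end{lem}
\begin{proof}
Let $d=\deg f$, and suppose that $G$ is a factor of degree $m$, with $1\leq m<d$. Up to a constant, its top homogeneous part is $\prod_{i=1}^m(X-\theta_iY)$, where $\theta_i^d=\xi$. Put $p_j=\sum_i\theta_i^j$. The sum of the $j$-th powers of the roots of $G(X,y)$ is a polynomial in $y$ of degree at most $j$, in which $y^j$ has coefficient $p_j$.

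Let $M$ be the matrix indexed by pairs $(y,x)$ of roots of $f$, with entry $1$ if $G(x,y)=0$, and $0$ otherwise. If $f(y)=0$, then $G(X,y)$ divides $f(X)$, so its roots are distinct roots of $f$. Identify the functions on the roots of $f$ with the polynomials of degree less than $d$. In the basis of monomials, $M$ is then triangular, with eigenvalues $p_0,\ldots,p_{d-1}$. Exchanging $X$ and $Y$, we see that the transpose of $M$ has eigenvalues $p_{-j}=|\xi|^{-2j/d}\,\overline{p_j}$ for $0\leq j<d$. Hence
\[
\sum_{j=0}^{d-1}|p_j|=\sum_{j=0}^{d-1}|\xi|^{-2j/d}|p_j|.
\]
As $|\xi|\neq1$, this forces $p_1=\cdots=p_{d-1}=0$. Since $m<d$, Newton's identities show that all the $\theta_i$ vanish, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
Write $\xi=a_1/a_2$, and apply Lemma~\ref{lem:irr} and Theorem~\ref{thm:main} with $r=2$ and $f_1=f_2=f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
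There are at most $2|S|$ pairs $(s,s')$ with $s'=\pm s$, and each gives at most $|A|\deg f$ solutions. By Theorem~\ref{thm:ratio}, every other pair gives at most $C_f$ solutions. The total is $O_f(|A||S|+|S|^2)=O_f(|A||S|)$. The Cauchy--Schwarz inequality now yields $|f(A)\cdot S|\gg_f|A||S|$. For the last assertion, take $S=f(A)$, which has at least $|A|/\deg f$ elements.
\end{proof}

\end{document}
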